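# Pólya's conjecture within ten per cent, and sharp semiclassical inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Dirichlet eigenvalue of every bounded open set in $\mathbb R^d$ is at least $\pi/\sqrt{12}>0.9$ times the bound conjectured by Pólya. Every Neumann eigenvalue is at most $1.22$ times that bound. We also prove three results with the sharp constant:

- the Neumann inequality for Riesz means of all orders $\gamma\ge\frac12$, on all bounded open sets;
- Pólya's Neumann conjecture for all cylinders;
- Pólya's Dirichlet conjecture for all solids of revolution whose sections are discs.

The first of these settles the Neumann case of the asymptotic shape optimization problem of Frank and Larson for all $\gamma>0$. Pólya's conjecture for general domains remains open.

## 1. Introduction

Throughout, $\Omega\subset\mathbb R^d$, $d\ge2$, is a bounded open set, with no assumption on its boundary or topology. The *index* $\operatorname{ind}(q,X)$ of a Hermitian form $q$ is the supremum of the dimensions of the subspaces of $X$ on which $q$ is negative definite. Put

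$$q_\lambda[u]=\int_\Omega\big(|\nabla u|^2-\lambda|u|^2\big),\qquad N_D(\lambda)=\operatorname{ind}(q_\lambda,H^1_0(\Omega)),\qquad N_N(\lambda)=\operatorname{ind}(q_\lambda,H^1(\Omega)).$$

These count the Dirichlet eigenvalues $\lambda_1\le\lambda_2\le\dots$ and the Neumann eigenvalues $0=\mu_0\le\mu_1\le\dots$ below $\lambda$. If the Neumann spectrum is not discrete, the $\mu_j$ are the min–max values and $N_N$ may be infinite. For $\gamma>0$ the Neumann Riesz mean is

$$R_N^\gamma(\lambda)=\sum_j(\lambda-\mu_j)_+^\gamma=\gamma\int_0^\infty N_N(\lambda-s)s^{\gamma-1}\,ds .$$

Let $\omega_d$ be the volume of the unit ball, and set

$$L_{\gamma,d}=\frac1{(2\pi)^{d}}\int_{|\xi|<1}(1-|\xi|^2)^\gamma\, d\xi=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\Gamma(\gamma+1+\frac d2)},\qquad W(\lambda)=L_{0,d}|\Omega|\lambda^{d/2}.$$

Pólya's conjecture (1954) states that $N_D(\lambda)\le W(\lambda)\le N_N(\lambda)$ for all $\lambda>0$. Equivalently,

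$$\mu_j\le p_j\le\lambda_j,\qquad\text{where } p_j=4\pi^2\Big(\frac{j}{\omega_d|\Omega|}\Big)^{2/d}.$$

### Previous results

**Special domains.** The conjecture is known for tiling domains [P, Ke], balls [FLPS1, FLPS2, Li1], and annuli and spherical shells [FLPS3, DS, Li2]. It is also known for products in which a factor of dimension at least two satisfies it [La], and for thin products and certain perforated domains (see [HJLW]). Tang and Wang recently proved it for simply connected planar domains, assumed Lipschitz in the Neumann case [TW1, TW2].

**General domains.** The classical bounds of Berezin [B], Li–Yau [LY] and Kröger [Kr] are

$$N_D\le\Big(1+\frac2d\Big)^{d/2}W,\qquad N_N\ge\frac2{d+2}\,W. \tag{1}$$

In the plane they give $\lambda_j\ge\frac12p_j$ and $\mu_j\le2p_j$. Wang and Xie [WX] improved the Dirichlet constant by refining the Fourier argument of Li and Yau. The best explicit planar bound known to us is Speciel's $\lambda_j\ge\frac23p_j$ [Sp].

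**Riesz means.** Pólya's conjecture predicts

$$R^\gamma_N(\lambda)\ge L_{\gamma,d}|\Omega|\lambda^{\gamma+d/2} \tag{2}$$

for all $\gamma>0$. For general domains this was known for $\gamma\ge1$ [Kr, La], the range in which $s\mapsto(\lambda-s)_+^\gamma$ is convex. For convex domains, Frank and Larson [FL] proved it for some unspecified $\gamma<1$ depending on $d$.

### New results

**Theorem 1.** *For every bounded open $\Omega\subset\mathbb R^d$ and every $\lambda>0$,*

$$N_D(\lambda)\le C_d\,W(\lambda),\qquad C_d=\frac{2\omega_{d-1}}{\omega_d\sqrt{d+1}}\Big(1+\frac1d\Big)^{d/2}<\sqrt{\frac{2e}{\pi}}, \tag{3}$$

$$N_N(\lambda)\ge c_d\,W(\lambda),\qquad c_d=\frac{4\omega_{d-1}}{(d+1)\,\omega_d}. \tag{4}$$

*In particular, in every dimension and for every $j\ge1$,*

$$\lambda_j\ge\frac{\pi}{\sqrt{12}}\,p_j>0.906\,p_j,\qquad \mu_j\le1.22\,p_j. \tag{5}$$

The table compares these constants with (1). The conjectured value is $1$ in every entry. The variationally defined constants of [WX] are not tabulated.

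| $d$ | 2 | 3 | 4 | 5 | $d\to\infty$ |
|---|---|---|---|---|---|
| Berezin–Li–Yau | 2 (1.5 in [Sp]) | 2.152 | 2.250 | 2.319 | 2.718 |
| $C_d$ | **1.103** | **1.155** | **1.186** | **1.207** | **1.315** |
| Kröger | 0.500 | 0.400 | 0.333 | 0.286 | $\sim2/d$ |
| $c_d$ | **0.849** | **0.750** | **0.679** | **0.625** | $\sim\sqrt{8/(\pi d)}$ |

The inequalities that follow have the sharp constant.

**Theorem 2.** *Inequality (2) holds for every bounded open $\Omega\subset\mathbb R^d$, every $\lambda>0$ and every $\gamma\ge\frac12$.*

**Corollary 3.** *Pólya's inequality $N_N\ge W$ holds for every cylinder $\Sigma\times(0,L)$, where $\Sigma\subset\mathbb R^{d-1}$ is any bounded open set and $L>0$.*

**Corollary 4.** *Let $d\ge2$ and $\gamma>0$. Let $\Omega_\lambda$ minimize $R_N^\gamma(\lambda)$ among bounded convex open sets of unit volume. Then, up to translations, $\Omega_\lambda$ converges to a ball in the Hausdorff distance as $\lambda\to\infty$.*

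Frank and Larson [FL] proved Corollary 4 for $d=2$, and the case $d=3$ follows from [FL] and [TW2]. For $d\ge4$ the admissible range of $\gamma$ depended on an unknown critical exponent.

**Theorem 5.** *Let $d\ge3$. Suppose that every section $\{x\in\mathbb R^2:(x,y)\in\Omega\}$, $y\in\mathbb R^{d-2}$, is empty or a disc centred at $0$. Then $N_D(\lambda)\le W(\lambda)$ for all $\lambda>0$.*

Theorem 5 covers every convex domain that is invariant under the rotations of a two-dimensional plane, such as spheroids and circular cones. It also gives a short proof for balls that uses no Bessel functions.

### Method

Behrndt and ter Elst [BtE] treat the Dirichlet-to-Neumann map as a selfadjoint *linear relation*, namely the space of Cauchy data. This relation exists at every real energy. Dirichlet eigenfunctions give its multivalued part, Neumann eigenfunctions give its kernel, and its energy derivative is, up to sign, the squared $L^2$ norm of the solution [BtE, §4]. Its Cayley transform is therefore a unitary whose eigenvalues rotate monotonically through both spectra.

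We use an analogous unitary on a hyperplane that sweeps across $\Omega$. We measure the Cauchy data against one Fourier multiplier, the same for all sections. The total speed of rotation is then controlled by the measure of the section, however irregularly the section changes.

Treating the transverse variables as matrix indices is an idea of Laptev and Weidl [La, LW]. Tang and Wang also count eigenphases, but of a different unitary, obtained by transport along the boundary curve of a planar domain.

We use one elementary fact repeatedly. Let $S$ be a Fourier multiplier on $L^2(\mathbb R^n)$ with bounded symbol $s\in L^2$, and let $P$ be multiplication by the indicator of a set $\Sigma$. Then

$$\operatorname{tr}(S^*PS)=(2\pi)^{-n}|\Sigma|\int|s(\eta)|^2\,d\eta. \tag{6}$$

We write $\Pi_m$ for orthogonal projections of rank $m$ in $L^2(\mathbb R^n)$ that increase strongly to the identity. We identify $\operatorname{ran}\Pi_m$ with $\mathbb C^m$.

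## 2. Counting with the Dirichlet-to-Neumann relation

The following lemma belongs to classical matrix oscillation theory; compare [A, Ch. 10]. We give a full proof.

**Lemma 6.** *Let $A,B$ be bounded measurable functions on $[0,T]$ with values in the Hermitian $m\times m$ matrices. Assume that $A\ge\varepsilon I$ for some $\varepsilon>0$, and that $B\le A$. For $w:[0,T]\to\mathbb C^m$ put*

$$h[w]=\int_0^T\big(\langle A^{-1}w',w'\rangle-\langle Bw,w\rangle\big)\,dt .$$

*Then*

$$\operatorname{ind}(h,H^1_0)\le\frac1\pi\int_0^T\operatorname{tr}A\,dt,\qquad \operatorname{ind}(h,H^1)\ge\frac1\pi\int_0^T\operatorname{tr}B\,dt .$$

*Proof.* Call the two cases (D) and (N). In each case $h$ defines a selfadjoint operator in $L^2$ with compact resolvent, and the index is the number of its negative eigenvalues.

For $z\in\mathbb R$, let the $m\times m$ matrices $X(t,z)$ and $Y(t,z)$ solve

$$X'=AY,\qquad Y'=-(B+z)X .$$

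The initial value $(X,Y)|_{t=0}$ is $(0,I)$ in case (D) and $(I,0)$ in case (N). The space $\{(Xc,Yc):c\in\mathbb C^m\}$ is the Dirichlet-to-Neumann relation at the point $t$. The multiplicity of $z$ as an eigenvalue is $\dim\ker X(T,z)$ in case (D) and $\dim\ker Y(T,z)$ in case (N).

*Step 1: the Cayley transform.* We have

$$(X^*Y)'=Y^*AY-X^*(B+z)X, \tag{7}$$

so $X^*Y$ is Hermitian. Hence $(Y\pm iX)^*(Y\pm iX)=X^*X+Y^*Y$, which is positive definite by uniqueness for the differential equation. Put $F=Y-iX$. Then $U=(Y+iX)F^{-1}$ is unitary. The matrices

$$x=XF^{-1}=\frac{U-I}{2i},\qquad y=YF^{-1}=\frac{U+I}{2}$$

satisfy $xx^*+yy^*=I$ and $2x^*y=\operatorname{Im}U$. The multiplicity of $z$ equals $\dim\ker(U(T,z)-I)$ in case (D) and $\dim\ker(U(T,z)+I)$ in case (N).

For $\partial=\partial_t$ or $\partial=\partial_z$, direct differentiation gives

$$-iU^*\partial U=2(F^{-1})^*\,(Y^*\partial X-X^*\partial Y)\,F^{-1}. \tag{8}$$

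Write $\det U=e^{i\Theta}$ with $\Theta(t,z)$ continuous. Normalize by $\Theta(0,z)=0$ in case (D) and $\Theta(0,z)=m\pi$ in case (N).

*Step 2: motion in $t$.* At $z=0$, (8) gives $\partial_t\Theta=2\operatorname{tr}(Ayy^*+Bxx^*)$. Since $B\le A$ and $xx^*+yy^*=I$,

$$2\int_0^T\operatorname{tr}B\,dt\le\Theta(T,0)-\Theta(0,0)\le2\int_0^T\operatorname{tr}A\,dt. \tag{9}$$

Choose $z_0<0$ with $B+z_0\le-I$. Then all eigenvalues exceed $z_0$. By (7), $X^*Y\ge0$ at $z=z_0$, so $\operatorname{Im}U(t,z_0)\ge0$ for all $t$. The eigenvalues of $U(t,z_0)$ therefore have arguments in $[0,\pi]$. By continuity in $t$, these arguments sum to $\Theta(t,z_0)$.

*Step 3: motion in $z$.* The differential equation gives $(Y^*\partial_zX-X^*\partial_zY)'=X^*X$. By (8), at $t=T$,

$$-iU^*\partial_zU=2(F^{-1})^*\Big(\int_0^TX^*X\,dt\Big)F^{-1}.$$

This is positive definite, because $Xc\equiv0$ forces $Yc\equiv0$ and hence $c=0$.

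The unitary family $U(T,\cdot)$ is real analytic. By Rellich's theorem [Ka, Ch. II], its eigenvalues can be written as $e^{i\theta_1(z)},\dots,e^{i\theta_m(z)}$ with analytic $\theta_j$ and analytic eigenvectors. The last display gives $\theta_j'>0$. Normalize by $\theta_j(z_0)\in[0,\pi]$. By Step 2, $\sum_j\theta_j(z)=\Theta(T,z)$.

*Step 4: counting.* In case (D), $\theta_j$ meets $2\pi\mathbb Z$ at most $\theta_j(0)/2\pi$ times on $(z_0,0)$. So the index is at most $\Theta(T,0)/2\pi$.

In case (N), $\theta_j(z_0)<\pi$, since $z_0$ is not an eigenvalue. Thus $\theta_j$ meets $\pi+2\pi\mathbb Z$ at least $(\theta_j(0)-\pi)/2\pi$ times on $(z_0,0)$. So the index is at least $(\Theta(T,0)-m\pi)/2\pi$.

Both claims now follow from (9). ∎

## 3. Proof of Theorem 1

Let $n=d-1$. After a translation, $\Omega\subset(0,T)\times\mathbb R^n$, with coordinates $(t,y)$. Let $\Omega_t=\{y:(t,y)\in\Omega\}$, and let $P_t$ be multiplication by the indicator of $\Omega_t$. In this section $\|\cdot\|$ is the norm of $L^2(\mathbb R^n)$.

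### 3.1. The Dirichlet bound

Fix $\alpha>0$. Let $K$ be the Fourier multiplier on $L^2(\mathbb R^n)$ with symbol

$$K(\eta)=\frac{(\lambda+\alpha^2-|\eta|^2)_+}{2\alpha},$$

and let $S=K^{1/2}$. By density, there is a subspace $E\subset C_c^\infty(\Omega)$ of dimension $N_D(\lambda)$ on which $q_\lambda$ is negative definite.

Regard $u\in E$ as a function of $t$ with values in $L^2(\mathbb R^n)$. Both $u$ and $u'=\partial_tu$ are supported in $\Omega$, so

$$P_tu=u,\qquad P_tu'=u'. \tag{10}$$

Expanding $\|P_tKu-\alpha u\|^2\ge0$ and using (10), we obtain

$$\|P_tKu\|^2\ge\langle(2\alpha K-\alpha^2)u,u\rangle\ge\lambda\|u\|^2-\|\nabla_yu\|^2 .$$

Hence the form $\int_0^T(\|u'\|^2-\|P_tKu\|^2)\,dt$ is negative definite on $E$. Since $E$ is finite dimensional and $S\Pi_mS\to K$ strongly, we can fix $m$ such that

$$\int_0^T\big(\|u'\|^2-\|P_tS\Pi_mSu\|^2\big)\,dt<0\qquad\text{for all }u\in E\setminus\{0\}. \tag{11}$$

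For $\varepsilon>0$ define

$$b(t)=\Pi_mSP_t,\qquad A(t)=b(t)b(t)^*+\varepsilon I\ \text{ on }\mathbb C^m,\qquad w=\Pi_mSu .$$

Then $w\in H^1_0((0,T);\mathbb C^m)$, and $w'=bu'$ by (10). Since $b^*(bb^*+\varepsilon)^{-1}b\le I$,

$$\langle A^{-1}w',w'\rangle\le\|u'\|^2,\qquad \langle Aw,w\rangle\ge\|b^*w\|^2=\|P_tS\Pi_mSu\|^2 .$$

Let $h$ be the form of Lemma 6 with $B=A$. By (11), $h[w]<0$ whenever $u\ne0$. In particular, the linear map $u\mapsto w$ is injective. Lemma 6 and (6) give

$$N_D(\lambda)\le\frac1\pi\int_0^T\operatorname{tr}A\,dt\le\frac{|\Omega|}{\pi(2\pi)^n}\int K(\eta)\,d\eta+\frac{\varepsilon mT}{\pi}.$$

Letting $\varepsilon\to0$ yields

$$N_D(\lambda)\le\frac{L_{1,d-1}|\Omega|}{2\pi\alpha}\,(\lambda+\alpha^2)^{(d+1)/2}.$$

Now take $\alpha^2=\lambda/d$ and insert

$$L_{1,d-1}=\frac{2\omega_{d-1}}{(d+1)(2\pi)^{d-1}},\qquad L_{0,d}=\frac{\omega_d}{(2\pi)^d}.$$

The result is $N_D(\lambda)\le C_dW(\lambda)$.

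### 3.2. The Neumann bound

Like Kröger, we use band-limited trial functions, but only in the variable $y$. Put $k=\sqrt\lambda$. Let $(\varphi_j)$ be an orthonormal basis of the space of functions in $L^2(\mathbb R^n)$ whose Fourier transform is supported in $\{|\eta|\le k\}$. By Parseval's identity, for every $y$,

$$\sum_j|\varphi_j(y)|^2=\int_{|\eta|<k}\frac{d\eta}{(2\pi)^n},\qquad \sum_j|\nabla\varphi_j(y)|^2=\int_{|\eta|<k}\frac{|\eta|^2\,d\eta}{(2\pi)^n}.$$

For $c\in\mathbb C^m$ write $\varphi_c=\sum_{j\le m}c_j\varphi_j$. Define Hermitian matrices $V_m(t)$ by

$$\langle V_m(t)c,c\rangle=\int_{\Omega_t}\big(\lambda|\varphi_c|^2-|\nabla\varphi_c|^2\big)\,dy .$$

Then $-\lambda I\le V_m\le\lambda I$. Monotone convergence, applied to each of the two sums above, gives

$$\lim_{m\to\infty}\int_0^T\operatorname{tr}V_m\,dt=L_{1,d-1}|\Omega|\lambda^{(d+1)/2}. \tag{12}$$

For $w\in H^1((0,T);\mathbb C^m)$, the function $u(t,y)=\varphi_{w(t)}(y)$ restricts to an element of $H^1(\Omega)$. Since $\int_{\Omega_t}|\varphi_c|^2\le|c|^2$, for every $\kappa\ge0$ we have

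$$q_{\lambda-\kappa^2}[u]\le\int_0^T\big(|w'|^2+\kappa^2|w|^2-\langle V_mw,w\rangle\big)\,dt. \tag{13}$$

If the right side is negative definite on a subspace, then $w\mapsto u|_\Omega$ is injective on that subspace. Hence $N_N(\lambda-\kappa^2)$ is at least the index of the right side.

For $\kappa=0$ the right side equals $k\,h[w]$, with $A=kI$ and $B=V_m/k\le A$. Lemma 6 and (12) give

$$N_N(\lambda)\ge\frac1\pi L_{1,d-1}|\Omega|\lambda^{d/2}=c_dW(\lambda).$$

### 3.3. The constants

Log-convexity of $\Gamma$ gives

$$\frac d{2\pi}\le\Big(\frac{\omega_{d-1}}{\omega_d}\Big)^2\le\frac{d+1}{2\pi}.$$

Hence $C_d^2<2e/\pi$ and $c_d^{-2}\le\pi(d+1)^2/(8d)$.

By (3) and (4), $\lambda_j\ge C_d^{-2/d}p_j$ and $\mu_j\le c_d^{-2/d}p_j$. For $d\le5$, (5) follows from the explicit constants, where $C_2^{-1}=\pi/\sqrt{12}$. For $d\ge6$ we have $C_d^{-2/d}>(\pi/2e)^{1/6}>0.91$. Also $\pi(d+1)^2/(8d)<1.22^d$: this holds at $d=6$, and afterwards the left side grows by a factor less than $8/7$ at each step. ∎

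## 4. Two trace inequalities

Let $V:\mathbb R\to\mathbb C^{m\times m}$ be measurable and Hermitian. Assume that $V(t)=0$ for $t\ge T$ and that $\|V(t)\|\le Ce^{2t}$. Let $-\kappa_j^2$, with $\kappa_j>0$, be the negative eigenvalues of $-d^2/dt^2-V$ in $L^2(\mathbb R;\mathbb C^m)$, repeated according to multiplicity.

**Lemma 7.**

*(a) If $V$ vanishes outside $[0,T]$, then*
$$\sum_j\kappa_j\ge\frac14\int\operatorname{tr}V\,dt .$$

*(b) If $V(t)=e^{2t}M(t)$, where $M\ge0$ is nonincreasing in the matrix order, then*
$$\sum_j(2\kappa_j-1)_+\le\frac12\int\operatorname{tr}V\,dt .$$

Part (a) is known: see [GGM, Sc] for $m=1$ and the trace formulas of [LW] for matrices. It allows $V$ to change sign, which we need. The proof of (b) adapts the contractivity behind the Zakharov–Shabat trace formula [ZS] to a shifted line. We prove both parts.

*Proof.* For $\operatorname{Re}\kappa\ge0$, $\kappa\ne0$, solve

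$$Z(t)=I-\int_{-\infty}^t\frac{1-e^{-2\kappa(t-s)}}{2\kappa}\,V(s)Z(s)\,ds$$

by iteration. The solution is holomorphic in $\operatorname{Re}\kappa>0$ and satisfies $\|Z(t)-I\|\le e^{\|V\|_{L^1}/|\kappa|}-1$. The matrix $X=e^{\kappa t}Z$ solves $X''=(\kappa^2-V)X$, and

$$Y:=X'+\kappa X=e^{\kappa t}\Big(2\kappa I-\int_{-\infty}^tVZ\,ds\Big).$$

Put $J(\kappa)=(2\kappa)^{-1}e^{-\kappa T}Y(T)$ and $a(\kappa)=\det J(\kappa)$. Uniformly as $|\kappa|\to\infty$ in the closed right half-plane,

$$a(\kappa)=1-\frac1{2\kappa}\int\operatorname{tr}V\,dt+O(|\kappa|^{-2}). \tag{14}$$

For $\operatorname{Re}\kappa>0$, the solution $Xc$ is square integrable exactly when $J(\kappa)c=0$. Every eigenfunction with eigenvalue $-\kappa^2$ has this form. Indeed, its Wronskian with $X$ is constant and vanishes at $-\infty$, and the solutions with zero Wronskian form the $m$-dimensional space $\{Xc\}$.

So the zeros of $a$ in $\operatorname{Re}\kappa>0$ are the $\kappa_j$. The order of each zero is at least $\dim\ker J(\kappa_j)$, which is the multiplicity of the eigenvalue.

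*Proof of (a).* Here $X(0)=I$ and $X'(0)=\kappa I$, so $a$ is meromorphic in $\mathbb C$.

We first show that the order of each zero equals the multiplicity. Let $\kappa>0$, let $0\ne c\in\ker Y(T)$, and put $w=Xc$. Denote $\partial_\kappa$ by a dot. Integrating the identity $(\langle\dot w',w\rangle-\langle\dot w,w'\rangle)'=2\kappa|w|^2$ over $[0,T]$ gives

$$\langle\dot Y(T)c,w(T)\rangle=|c|^2+|w(T)|^2+2\kappa\int_0^T|w|^2\,dt>0 .$$

On the other hand $X^*Y=Y^*X$, so $w(T)\perp\operatorname{ran}Y(T)$. Thus $\dot Y(T)$ maps $\ker Y(T)$ bijectively onto a complement of $\operatorname{ran}Y(T)$. Expanding the determinant in a basis that extends a basis of $\ker Y(T)$ shows that the order of the zero is exactly $\dim\ker Y(T)$.

Next let $\kappa=ip$ with $p\in\mathbb R\setminus\{0\}$, and let $w=Xc$ for any $c$. Since $\operatorname{Im}\langle w',w\rangle$ is constant, so is $|w'+ipw|^2-|w'-ipw|^2$. Its value at $t=0$ is $4p^2|c|^2$. Hence $|J(ip)c|\ge|c|$, and so $|a(ip)|\ge1$.

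By meromorphy and (14), there are finitely many $\kappa_j$. The meromorphic function

$$f(\kappa)=\frac1{a(\kappa)}\prod_j\frac{\kappa-\kappa_j}{\kappa+\kappa_j}$$

has no poles in $\operatorname{Re}\kappa>0$. It is bounded by $1$ on the imaginary axis, so it has no poles there either. It tends to $1$ at infinity in the right half-plane. By the maximum principle, $|f|\le1$ in that half-plane. By (14),

$$f(\kappa)=1+\frac1\kappa\Big(\frac12\int\operatorname{tr}V\,dt-2\sum_j\kappa_j\Big)+O(\kappa^{-2})\qquad(\kappa\to+\infty).$$

The bracket must therefore be nonpositive.

*Proof of (b).* We may assume that $M$ is smooth. To see this, convolve $M$ with a smooth probability density supported in $(0,\delta)$. This preserves the hypotheses, with $T+\delta$ in place of $T$. It does not decrease $M$, and hence does not decrease the $\kappa_j$. It multiplies $\int\operatorname{tr}V$ by at most $e^{2\delta}$, and we can let $\delta\to0$ at the end.

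Let $\operatorname{Re}\kappa=\frac12$, and put $w=Xc$ and $v=Yc$. Then

$$w'=v-\kappa w,\qquad v'=\kappa v-e^{2t}Mw .$$

Consequently the energy $\mathcal E=e^{-t}|v|^2+e^t\langle Mw,w\rangle$ satisfies

$$\mathcal E'=e^t\langle M'w,w\rangle\le0 .$$

Since $\mathcal E(-\infty)=|2\kappa c|^2$ and $\mathcal E(T)=|2\kappa J(\kappa)c|^2$, the matrix $J(\kappa)$ is a contraction. Thus $|a|\le1$ on the line $\operatorname{Re}\kappa=\frac12$.

The function

$$g(\kappa)=a(\kappa)\prod_{\kappa_j>1/2}\frac{\kappa+\kappa_j-1}{\kappa-\kappa_j}$$

involves a finite product and is holomorphic in $\operatorname{Re}\kappa\ge\frac12$. It is bounded by $1$ on the boundary line and tends to $1$ at infinity. Hence $|g|\le1$ in this half-plane. By (14),

$$g(\kappa)=1+\frac1\kappa\Big(\sum_j(2\kappa_j-1)_+-\frac12\int\operatorname{tr}V\,dt\Big)+O(\kappa^{-2})\qquad(\kappa\to+\infty),$$

and again the bracket must be nonpositive. ∎

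## 5. The sharp Neumann results

**Proof of Theorem 2.** Extend the matrix $V_m$ of §3.2 by zero to $\mathbb R$. Let $-\kappa_j^2$ be the negative eigenvalues of $-d^2/dt^2-V_m$ on the line. For $w\in H^1(\mathbb R;\mathbb C^m)$, the right side of (13) can only increase when the integral is extended to $\mathbb R$. Therefore

$$N_N(\lambda-\kappa^2)\ge\#\{j:\kappa_j>\kappa\}\qquad(\kappa>0).$$

Integrating in $\kappa$ and using Lemma 7(a), we get

$$R_N^{1/2}(\lambda)=\int_0^\infty N_N(\lambda-\kappa^2)\,d\kappa\ge\sum_j\kappa_j\ge\frac14\int\operatorname{tr}V_m\,dt .$$

Let $m\to\infty$. By (12) and the identity $\frac14L_{1,d-1}=L_{1/2,d}$, this proves (2) for $\gamma=\frac12$.

For $\gamma>\frac12$ we use the argument of Aizenman and Lieb [AL]. With $\mathrm B$ the beta function,

$$R_N^\gamma(\lambda)=\frac1{\mathrm B(\frac32,\gamma-\frac12)}\int_0^\lambda R_N^{1/2}(\lambda-s)\,s^{\gamma-3/2}\,ds .$$

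The right sides of (2) satisfy the same identity, so (2) follows. ∎

**Proof of Corollary 3.** Let $N_N^\Sigma$ be the Neumann counting function of $\Sigma$. By separation of variables and monotonicity of $N_N^\Sigma$,

$$N_N(\lambda)\ge\sum_{j\ge0}N_N^\Sigma\Big(\lambda-\frac{\pi^2j^2}{L^2}\Big)\ge\frac L\pi\int_0^\infty N_N^\Sigma(\lambda-\kappa^2)\,d\kappa\ge\frac L\pi L_{1/2,d-1}|\Sigma|\lambda^{d/2}=W(\lambda).$$

The last inequality is Theorem 2 for $\Sigma$. When $d=2$, it follows instead from the explicit spectrum of a union of intervals. ∎

**Proof of Corollary 4.** Let $\gamma_n^N$ be the infimum of the exponents for which (2) holds on all bounded convex open subsets of $\mathbb R^n$. Frank and Larson [FL, §1.4] prove that minimizers exist, and that they converge as stated whenever $\gamma>(\gamma_{d-1}^N-\frac12)_+$. One has $\gamma_1^N=0$, and Theorem 2 gives $\gamma_n^N\le\frac12$ for $n\ge2$. So the condition holds for every $\gamma>0$. ∎

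## 6. Proof of Theorem 5

Now let $n=d-2$, and write $x=e^t(\cos\theta,\sin\theta)$. Let $P_t$ be multiplication in $L^2(\mathbb R^n)$ by the indicator of

$$\Sigma_t=\{y:((e^t,0),y)\in\Omega\}.$$

By hypothesis, $P_t$ is nonincreasing in $t$ and vanishes for large $t$. Moreover $|\Omega|=2\pi\int e^{2t}|\Sigma_t|\,dt$.

Let $S$ be the Fourier multiplier with symbol $(\lambda-|\eta|^2)_+^{1/2}$. Put

$$\beta(t)=e^t\,\Pi_mSP_t,\qquad V(t)=\beta(t)\beta(t)^*=e^{2t}\,\Pi_mSP_tS\Pi_m .$$

Lemma 7(b) applies to $V$. Together with (6), it gives for every $m$

$$\sum_j(2\kappa_j-1)_+\le\frac12L_{1,d-2}\,\lambda^{d/2}\int e^{2t}|\Sigma_t|\,dt=\frac{L_{1,d-2}}{4\pi}|\Omega|\lambda^{d/2}=W(\lambda). \tag{15}$$

Rotations in $x$ commute with the Dirichlet Laplacian, so $N_D(\lambda)=\sum_{l\in\mathbb Z}n_l$. Here $n_l=n_{-l}$ is the index of $q_\lambda$ on functions of the form $f(t,y)e^{il\theta}$, and only finitely many $n_l$ are nonzero. We claim that, for all sufficiently large $m$,

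$$n_l\le\#\{j:\kappa_j>|l|+1\}\qquad\text{for all }l\in\mathbb Z. \tag{16}$$

Given (16), the theorem follows from (15):

$$N_D(\lambda)\le\sum_j\#\{l\in\mathbb Z:|l|<\kappa_j-1\}\le\sum_j(2\kappa_j-1)_+\le W(\lambda).$$

To prove (16), it suffices to treat one $l\ge0$ at a time. Put $\kappa=l+1$. Projection onto an angular mode preserves $C_c^\infty(\Omega)$. Hence $q_\lambda$ is negative definite on an $n_l$-dimensional space $E$ of functions $u=f(t,y)e^{il\theta}\in C_c^\infty(\Omega)$. From now on, norms are $L^2$ norms that include integration over $t\in\mathbb R$.

Put $g=lf-f'$, where $f'=\partial_tf$. Then $g=P_tg$. The function $f$ vanishes for large $t$, and $f'$ and $lf$ are $O(e^t)$ as $t\to-\infty$. So $\|g\|^2=\|f'\|^2+l^2\|f\|^2$, and

$$\frac{q_\lambda[u]}{2\pi}=\|g\|^2+\|e^t\nabla_yf\|^2-\lambda\|e^tf\|^2\ge\|g\|^2-\|e^tSf\|^2 .$$

Let $\chi=e^t\,\Pi_mSf$. Since $E$ is finite dimensional, for all large $m$ we have

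$$\|\chi\|>\|g\|\qquad\text{for all }u\in E\setminus\{0\}. \tag{17}$$

Because $(\kappa-\partial_t)(e^tf)=e^tg$ and $g=P_tg$, we also have $(\kappa-\partial_t)\chi=\beta g$.

Define $w=(\kappa+\partial_t)^{-1}\chi\in H^1(\mathbb R;\mathbb C^m)$. Then

$$\|\chi\|^2=\langle\chi,(\kappa+\partial_t)w\rangle=\langle\beta g,w\rangle\le\|g\|\,\|\beta^*w\| .$$

With (17), this gives $\|\beta^*w\|>\|\chi\|$ for $u\neq0$. In other words,

$$\int\langle Vw,w\rangle\,dt>\|w'\|^2+\kappa^2\|w\|^2 .$$

The map $u\mapsto w$ is linear, and this strict inequality shows that it is injective. By the min–max principle, $-d^2/dt^2-V$ has at least $n_l$ eigenvalues below $-\kappa^2$. This proves (16). ∎

## References

[AL] M. Aizenman, E. H. Lieb, On semi-classical bounds for eigenvalues of Schrödinger operators, *Phys. Lett. A* 66 (1978).

[A] F. V. Atkinson, *Discrete and Continuous Boundary Problems*, Academic Press, 1964.

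[BtE] J. Behrndt, A. F. M. ter Elst, Dirichlet-to-Neumann maps on bounded Lipschitz domains, *J. Differential Equations* 259 (2015).

[B] F. A. Berezin, Covariant and contravariant symbols of operators, *Math. USSR Izv.* 6 (1972).

[DS] G. Dai, Y. Sun, Pólya's conjecture for Neumann eigenvalues of annuli, arXiv:2610.05146.

[FLPS1] N. Filonov, M. Levitin, I. Polterovich, D. A. Sher, Pólya's conjecture for Euclidean balls, *Invent. Math.* 234 (2023).

[FLPS2] N. Filonov, M. Levitin, I. Polterovich, D. A. Sher, Pólya's conjecture for higher-dimensional Neumann balls, arXiv:2607.29305.

[FLPS3] N. Filonov, M. Levitin, I. Polterovich, D. A. Sher, Pólya's conjecture for Dirichlet eigenvalues of annuli, *J. London Math. Soc.* 113 (2026).

[FL] R. L. Frank, S. Larson, Semiclassical inequalities for Dirichlet and Neumann Laplacians on convex domains, arXiv:2410.04769.

[GGM] V. Glaser, H. Grosse, A. Martin, Bounds on the number of eigenvalues of the Schrödinger operator, *Comm. Math. Phys.* 59 (1978).

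[HJLW] X. He, R. Jiang, F. Lin, Z. Wang, New qualitative and quantitative estimates for Neumann eigenvalues toward Pólya's conjecture, arXiv:2610.19455.

[Ka] T. Kato, *Perturbation Theory for Linear Operators*, Springer, 1966.

[Ke] R. Kellner, On a theorem of Pólya, *Amer. Math. Monthly* 73 (1966).

[Kr] P. Kröger, Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space, *J. Funct. Anal.* 106 (1992).

[La] A. Laptev, Dirichlet and Neumann eigenvalue problems on domains in Euclidean spaces, *J. Funct. Anal.* 151 (1997).

[LW] A. Laptev, T. Weidl, Sharp Lieb–Thirring inequalities in high dimensions, *Acta Math.* 184 (2000).

[LY] P. Li, S.-T. Yau, On the Schrödinger equation and the eigenvalue problem, *Comm. Math. Phys.* 88 (1983).

[Li1] Y. Li, Pólya's conjecture for the Neumann eigenvalues on Euclidean balls, arXiv:2607.25958.

[Li2] Y. Li, Pólya's conjecture for Dirichlet eigenvalues of spherical shells and Aharonov–Bohm annuli, arXiv:2610.27707; Pólya's conjecture for Neumann eigenvalues of spherical shells, arXiv:2610.31464.

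[P] G. Pólya, On the eigenvalues of vibrating membranes, *Proc. London Math. Soc.* 11 (1961).

[Sc] U.-W. Schmincke, On Schrödinger's factorization method for Sturm–Liouville operators, *Proc. Roy. Soc. Edinburgh A* 80 (1978).

[Sp] R. Speciel, Planar Dirichlet eigenvalue bounds from a trace identity, arXiv:2610.05636.

[TW1] Q. Tang, Z. Wang, Strict Dirichlet Pólya inequality for simply connected planar domains, arXiv:2610.13139.

[TW2] Q. Tang, Z. Wang, Strict Neumann Pólya inequality for simply connected planar Lipschitz domains, arXiv:2612.14211.

[WX] Y. Wang, H. Xie, Improved leading coefficient in the individual Berezin–Li–Yau bound via energy orthogonality, arXiv:2609.23923; Improved Berezin–Li–Yau bounds for Dirichlet eigenvalues via Fourier coupling and frequency concentration, arXiv:2611.01741.

[ZS] V. E. Zakharov, A. B. Shabat, Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media, *Soviet Phys. JETP* 34 (1972).
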